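\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\dv}{\mathrm{div}\,}
\newcommand{\nap}{\nabla^{\perp}}
\def\<{\langle}
\def\>{\rangle}
\def\d{\partial}
\def\a{\alpha}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\proof{\noindent\emph{Proof: }}
\def\qed{\unskip\nobreak\hfill$\square$\medskip}

\begin{document}

\title{Complete stable minimal submanifolds\\ of codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study whether a complete oriented stable minimal submanifold of Euclidean
space with codimension two must be a complex hypersurface, up to a Euclidean
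factor. Micallef proved that this holds for parabolic surfaces in $\R^4$.

We show that the answer is negative in every dimension $n\geq 3$. The examples
are smooth, properly immersed and ruled by the higher normal spaces of a
$1$-isotropic surface. In $\R^5$ they may have two ends, with a closed
surface of any genus as cross section. We also show that three is the least
dimension for an example of finite topology: a complete oriented stable minimal
surface of finite topology in $\R^4$ is holomorphic, whatever its conformal type.
\end{abstract}

A minimal submanifold is called \emph{stable} if the second variation of volume is
nonnegative for all variations with compact support. In low dimension and
codimension one this is a very strong condition. Complete two-sided stable minimal
surfaces in $\R^3$ are planes, by do Carmo-Peng \cite{cp}, Fischer-Colbrie-Schoen
\cite{fs} and Pogorelov \cite{po}, and Chodosh-Li \cite{cl} obtained the same
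conclusion for hypersurfaces of $\R^4$. Moreover, Cao-Shen-Zhu \cite{csz} proved
that a complete oriented stable minimal hypersurface of any dimension $n\geq 3$
has a single end.

In codimension two there are many stable submanifolds, since complex hypersurfaces
minimize volume. We say that a minimal immersion $F\colon M^n\to\R^{n+2}$ is of
\emph{complex type} if there is an orthogonal splitting $\R^{n+2}=\C^m\oplus\R^k$,
$k\geq 0$, for which $F$ is locally the product of a complex hypersurface of
$\C^m$ with $\R^k$. For surfaces this means that $F$ is holomorphic with respect
to an orthogonal complex structure of $\R^4$. The counterpart of the stable
Bernstein problem is to decide in which dimensions a complete oriented stable
minimal submanifold has to be of complex type.

The basic result is due to Micallef \cite{mi}: \emph{a complete oriented stable
minimal surface in $\R^4$ is holomorphic if it is parabolic}. He reached the same
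conclusion under certain restrictions on the Gauss map, which left the question of
whether any such hypothesis is needed. For surfaces in higher codimension see
\cite{amp} and \cite{frs}. In large dimension the answer to the problem is
negative, already by the minimal graphs of Bombieri-De Giorgi-Giusti \cite{bdg}.
For even $n\geq 4$ one can also use complex hypersurfaces of the balanced
non-Kaehler Hermitian structures on Euclidean space of Baird-Wood \cite{bw1}.
In $\R^5$ there are singular examples, such as the cone over the Veronese surface
studied in \cite{la} and \cite{mu}, but we know of no earlier smooth and complete
one.

In this paper, we solve the problem for submanifolds of finite topology. The
answer is positive for $n=2$ and negative for every $n\geq 3$. The examples in
$\R^5$ also show that the theorem of Cao-Shen-Zhu fails in codimension two.

The construction rests on an idea of Dajczer-Vlachos \cite{dv}. They attach to
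each point of a $1$-isotropic surface in $\R^{n+2}$ the orthogonal complement of
its tangent and first normal planes, and obtain a complete ruled minimal
submanifold. We keep the directions of their rulings, but translate each ruling
to a position prescribed by holomorphic data. The result is again minimal, and
now its second variation is a sum of squares. Equations of the kind that define
our rulings are familiar from the theory of harmonic morphisms; see \cite{bw2}.
The use of complex normal fields in the second variation follows \cite{mi}.

The theorem for surfaces is proved separately, by estimating how far the ellipse
of curvature is from a circle. For surfaces of infinite topology our argument
requires the universal cover to be stable, and we do not settle that case in general.

\section{The isotropic plane bundles}

In this section, we describe the holomorphic data that determine the directions
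of the rulings.
\medskip

We write $\<\,,\>$ for the Euclidean inner product and for its complex bilinear
extension, and set $(a,b)=\<a,\bar b\>$ and $|a|^2=(a,a)$. Let $L^2$ be a Riemann
surface with local coordinate $z=x+iy$. An \emph{isotropic plane bundle} over
$L^2$ is a holomorphic subbundle $W\subset L^2\times\C^{n+2}$ of rank two such that
\be\label{iso}
\<w,\tilde w\>=0=\<w_z,\tilde w\>
\ee
for all local holomorphic sections $w,\tilde w$. Then $W\cap\bar W=0$, and there is
a real vector bundle $\Lambda$ of rank $n-2$ for which
$$
L^2\times\C^{n+2}=W\oplus\bar W\oplus(\Lambda\otimes\C)
$$
is orthogonal with respect to $(\,,)$.

A minimal surface $g\colon L^2\to\R^{n+2}$ is \emph{$1$-isotropic} if its ellipse
of curvature is everywhere a circle, that is, if the holomorphic curve $\xi=g_z$
satisfies
\be\label{xi}
\<\xi,\xi\>=0=\<\xi',\xi'\>.
\ee
Differentiating gives that $\xi''$ is orthogonal to $\xi$ and $\xi'$. Hence
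$W=\mathrm{span}\{\xi,\xi'\}$ is an isotropic plane bundle wherever it has rank two,
and $\Lambda$ is the bundle of rulings used in \cite{dv}. The examples we need come
from the Weierstrass representation of these surfaces described there.

\begin{proposition}\label{curve} For any $n\geq 3$ there is a polynomial curve
$\xi\colon\C\to\C^{n+2}$ of degree $2n-2$ that satisfies (\ref{xi}), spans
$\C^{n+2}$, and has $\xi$ and $\xi'$ linearly independent at every point.
If $n=3$, then $W=\mathrm{span}\{\xi,\xi'\}$ extends to an isotropic plane bundle
over $\C P^1$ with $W^*\cong\mathcal{O}(3)\oplus\mathcal{O}(3)$.
\end{proposition}

\proof Write $a^2=\<a,a\>$ and set
$$
\gamma=(z,z^2,\ldots,z^{n-2}),\quad
\sigma=\int_0^z(1-\gamma^2,i(1+\gamma^2),2\gamma)\,dz,\quad
\xi=(1-\sigma^2,i(1+\sigma^2),2\sigma).
$$
Then $\<\xi,\xi\>=0$ and $\<\xi',\xi'\>=4\<\sigma',\sigma'\>=0$. Since
$\xi_1-i\xi_2=2$ and $\sigma'$ has no zeros, the vectors $\xi,\xi'$ are independent.
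The components of $\xi$ span the same space as
$$
1,\;z,\;\ldots,\;z^{n-1},\;\;\int_0^z\gamma^2dz,\;\;
\sigma^2=4\sum_j\Big(\int_0^z\gamma_j\,dz\Big)^2-4z\int_0^z\gamma^2dz.
$$
The last two have degrees $2n-3$ and $2n-2$, because $(n-1)^2\neq 2n-3$. Thus these
$n+2$ polynomials are independent.

If $n=3$, the components of $\xi$ are a basis of the polynomials of degree at most
four. Hence the two partial derivatives of the quartic $z_0^4\xi(z_1/z_0)$ are cubic
maps that are independent on $\C^2\smallsetminus\{0\}$. They span $W$ for
$z_0\neq 0$ and give the extension.\qed

\section{The results}

We now define the ruled submanifolds and state the theorems. Those in dimension
$n\geq 3$ are proved in the next section and the one for surfaces in the last.
\medskip

Let $W$ be an isotropic plane bundle over $L^2$ and $\phi$ a holomorphic section of
$W^*$. We consider
\be\label{def}
M^n=\{(p,v)\in L^2\times\R^{n+2}:\<v,w\>=\phi(w)\;\;\mbox{for all}\;\;w\in W(p)\}
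\ee
together with the map $F_\phi\colon M^n\to\R^{n+2}$ given by $F_\phi(p,v)=v$.
The real linear map $v\mapsto\<v,\cdot\,\>\in W^*(p)$ is onto with kernel
$\Lambda(p)$. Therefore, the fiber of $M^n$ over $p$ is an affine subspace
$h(p)+\Lambda(p)$, where $h(p)\perp\Lambda(p)$ depends smoothly on $p$.

\begin{theorem}\label{main1} For any $W$ and $\phi$, the restriction of $F_\phi$ to
the open subset of its regular points is a stable minimal immersion.
\end{theorem}

Suitable choices of the data give complete examples without singular points. Recall
that $F$ is a \emph{cylinder} if some nonzero constant vector is everywhere tangent
to it, and \emph{substantial} if its image lies in no hyperplane.

\begin{theorem}\label{main2} For every $n\geq 3$ there is a proper, hence complete,
stable minimal immersion $F\colon M^n\to\R^{n+2}$ with $M^n$ diffeomorphic to $\R^n$
that is substantial, not a cylinder and not of complex type.
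\end{theorem}

In dimension three the base surface can be compact.

\begin{theorem}\label{main3} For every closed Riemann surface $L^2$ there is a proper
stable minimal immersion $F\colon L^2\times\R\to\R^5$ that is substantial, not a
cylinder and not of complex type. It has two ends, and the volume of
$\{|F|\leq R\}$ is $O(R^3)$.
\end{theorem}

The last result shows that there is no such example in dimension two.

\begin{theorem}\label{main4} Let $g\colon L^2\to\R^4$ be a complete connected oriented
minimal surface. Assume either that $g$ is stable and $L^2$ has finite topology, or
that the lift of $g$ to the universal cover is stable. Then $g$ is holomorphic with
respect to an orthogonal complex structure of $\R^4$.
\end{theorem}

\begin{remark}{\em The submanifolds in Theorems \ref{main2} and \ref{main3} are
immersed. We do not claim that they are embedded or that they minimize volume.}
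\end{remark}

\section{The proofs}

The second variation of a minimal immersion in the direction of a compactly
supported normal field $V$ is
$$
Q(V)=\int_M\big(|\nap V|^2-|A_V|^2\big)\,dM,
$$
where $A_V$ is the shape operator. We denote the second fundamental form by $\a$.

Write $F=F_\phi$ and take a local orthonormal frame $v_1,\ldots,v_{n-2}$ of
$\Lambda$. Then $M^n$ has coordinates $(z,t_1,\ldots,t_{n-2})$ in which
$F=h+\sum_at_av_a$. Set $\d_a=\d/\d t_a$ and
$$
X=\d_z-\sum_a\<F_z,v_a\>\d_a,\qquad Z=XF,\qquad Z_a=\d_aZ.
$$
The complex vector field $X$ is characterized by $Xz=1$, $X\bar z=0$ and
$Z\perp\Lambda$, so it does not depend on the frame. The vector $Z$ is an affine
function of the $t_a$, and $Z_a$ is the component of $(v_a)_z$ orthogonal to
$\Lambda$. Since $\<(v_a)_z,v_a\>=0$, the field $X$ is divergence free with respect to
$$
dm=dx\,dy\,dt_1\cdots dt_{n-2}.
$$

\begin{lemma}\label{struct} The vector $Z$ lies in $\bar W$, and for any holomorphic
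section $w$ of $W$ we have
\be\label{Z}
\<Z,w\>=(\phi(w))_z-\<F,w_z\>.
\ee
Moreover,
\be\label{XZ}
\bar XZ=-\sum_a(Z,Z_a)v_a\quad\mbox{and}\quad
[X,\bar X]=\sum_a\big((Z,Z_a)-(Z_a,Z)\big)\d_a.
\ee
\end{lemma}

\proof Applying $X$ to $\<F,w\>=\phi(w)$ gives (\ref{Z}), and applying $\bar X$ gives
$\<\bar Z,w\>=0$. Since also $\bar Z\perp\Lambda$, we obtain $\bar Z\in W$. It now
follows from (\ref{Z}) and (\ref{iso}) that
$$
\<\bar XZ,w\>=-\<\bar Z,w_z\>=0\quad\mbox{and}\quad
\<\bar XZ,\bar w\>=-\<Z,\overline{w_z}\>=0.
$$
Together with $\<\bar XZ,v_a\>=-\<Z,\bar Xv_a\>=-(Z,Z_a)$, this proves the first
equation in (\ref{XZ}). The second follows because $[X,\bar X]$ is tangent to the
fibers and $[X,\bar X]F=X\bar Z-\bar XZ$.\qed

Set $\mu=|Z|^2$. Since $\<Z,Z\>=0$ and $Z\perp\Lambda$, the map $F$ is regular exactly
where $\mu\neq 0$. At such points $X/\sqrt\mu$, $\bar X/\sqrt\mu$ and the $\d_a$ form
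a unitary frame of $TM\otimes\C$, and $dM=2\mu\,dm$. The complexified normal bundle is
$\mathcal{N}\oplus\bar{\mathcal{N}}$, where
$$
\mathcal{N}=\{s\in\bar W:(s,Z)=0\}.
$$
The line bundle $\mathcal{N}$ is parallel in the normal connection, being one of the
two null line subbundles.

\begin{lemma}\label{sff} On its regular set $F$ is minimal, and
$\beta=\a(X,X)$ and $\beta_a=\a(X,\d_a)$ lie in $\mathcal{N}$. If $s$ is a section of
$\mathcal{N}$ and $V=s+\bar s$, then
\be\label{AV}
|A_V|^2=\Big(\frac{2}{\mu^2}|\beta|^2+\frac{4}{\mu}\sum_a|\beta_a|^2\Big)|s|^2
=\frac12|\a|^2|V|^2.
\ee
Moreover, the derivatives of $s$ as a map into $\C^{n+2}$ satisfy
\be\label{Xs}
Xs=\nap_Xs\quad\mbox{and}\quad
|\bar Xs|^2=|\nap_{\bar X}s|^2+\Big(\frac1\mu|\beta|^2+\sum_a|\beta_a|^2\Big)|s|^2.
\ee
\end{lemma}

\proof We have $\a(\d_a,\d_b)=0$, and $\a(X,\bar X)=0$ by (\ref{XZ}). Thus $F$ is
minimal. The bundle $\bar W$ has local frames annihilated by $X$ and by the $\d_a$,
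so these fields take sections of $\bar W$ to sections of $\bar W$. Hence the normal
components $\beta$ of $XZ$ and $\beta_a$ of $Z_a$ lie in $\mathcal{N}$. Computing the
norms in the unitary frame gives (\ref{AV}).

Also $Xs\in\bar W$ and $(Xs,Z)=-(s,\bar XZ)=0$, so $Xs$ is normal. Finally, the tangent
component of $\bar Xs$ is determined by
$$
\<\bar Xs,Z\>=0,\qquad\<\bar Xs,\bar Z\>=-(s,\beta),\qquad\<\bar Xs,v_a\>=-(s,\beta_a),
$$
and (\ref{Xs}) follows.\qed

\noindent\emph{Proof of Theorem \ref{main1}:} Write a compactly supported normal field
as $V=s+\bar s$, where $s$ is a section of $\mathcal{N}$, and abbreviate
$\nap_a=\nap_{\d_a}$. By (\ref{AV}),
\be\label{Q}
\frac14Q(V)=\int\Big(|\nap_Xs|^2+|\nap_{\bar X}s|^2+\mu\sum_a|\nap_as|^2
-\Big(\frac1\mu|\beta|^2+2\sum_a|\beta_a|^2\Big)|s|^2\Big)dm.
\ee
Define $\kappa_a$ by $Z_a=\kappa_aZ+\beta_a$, and set
$$
\tau=\mu\sum_a\re\big((\bar\kappa_a-\kappa_a)(\nap_as,s)\big).
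$$
Then $\tau=\re([X,\bar X]s,s)$ by (\ref{XZ}). On the other hand,
$$
|Xs|^2-|\bar Xs|^2=([X,\bar X]s,s)+\bar X(Xs,s)-X(\bar Xs,s).
$$
The last two terms, multiplied by $dm$, are the divergence of the vector density
$((Xs,s)\bar X-(\bar Xs,s)X)\,dm$. This density is independent of the coordinates and
has compact support. Integrating and using (\ref{Xs}) yields
\be\label{hor}
\int|\nap_Xs|^2dm=\int\Big(|\nap_{\bar X}s|^2
+\Big(\frac1\mu|\beta|^2+\sum_a|\beta_a|^2\Big)|s|^2+\tau\Big)dm.
\ee

We next integrate along the rulings. Since $Z$ is affine on them,
$$
\d_a\mu=\mu(\kappa_a+\bar\kappa_a)\quad\mbox{and}\quad
\frac12\d_a^2\mu=|Z_a|^2=\mu|\kappa_a|^2+|\beta_a|^2.
$$
The first equation gives
$$
\mu\sum_a|\nap_as+\kappa_as|^2=\tau+\sum_a\Big(\mu|\nap_as|^2
+\frac12\,\d_a\mu\,\d_a|s|^2+\mu|\kappa_a|^2|s|^2\Big).
$$
Integrating the middle term by parts and using the second equation, we obtain
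\be\label{ver}
\int\mu\sum_a|\nap_as+\kappa_as|^2dm
=\int\Big(\tau+\sum_a\big(\mu|\nap_as|^2-|\beta_a|^2|s|^2\big)\Big)dm.
\ee
Substitution of (\ref{hor}) and (\ref{ver}) into (\ref{Q}) gives
$$
Q(V)=4\int\Big(2|\nap_{\bar X}s|^2+\mu\sum_a|\nap_as+\kappa_as|^2\Big)dm\geq 0,
$$
as we wished.\qed

\begin{lemma}\label{new} Assume that $F$ is an immersion and that on an open subset of
$L^2$ we have $W=\mathrm{span}\{\xi,\xi'\}$, where the holomorphic curve $\xi$ spans
$\C^{n+2}$. Then $F$ is substantial, not a cylinder and not of complex type.
\end{lemma}

\proof The line $\bar{\mathcal{N}}$ is the kernel of $\<Z,\cdot\,\>$ on $W$. Since $\xi$
spans $\C^{n+2}$, we have $\xi''\notin W$ at a generic point $p$ of the open subset.
As $\xi''\in W\oplus(\Lambda\otimes\C)$, there is $v\in\Lambda(p)$ with
$\<v,\xi''\>\neq 0$. Move to infinity along the ruling over $p$ in the direction $v$.
By (\ref{Z}), the value $\<Z,\xi\>$ stays constant while $\<Z,\xi'\>\to\infty$. Thus
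$\bar{\mathcal{N}}$ converges to the line spanned by $\xi(p)$.

It follows that the lines $\bar{\mathcal{N}}$ span $\C^{n+2}$. Hence $F$ is not a
cylinder. Nor is it of complex type, since in that case these lines would lie in a fixed
null subspace. Finally, a nonzero constant normal field has vanishing shape operator.
By (\ref{AV}) this would make $F$ totally geodesic, and hence a cylinder.\qed

\noindent\emph{Proof of Theorem \ref{main2}:} Take $L^2=\C$ and $\xi$ as in
Proposition \ref{curve}, and define $\phi$ so that (\ref{def}) reads
$$
\<v,\xi(z)\>=z^{2n-1},\qquad\<v,\xi'(z)\>=(2n-1)z^{2n-2}-1.
$$
Then $\<Z,\xi\>=1$ by (\ref{Z}), so $F$ is an immersion. Since $\xi$ has degree $2n-2$
and $|F||\xi(z)|\geq|z|^{2n-1}$, the coordinate $z$ is bounded wherever $F$ is bounded.
Thus $F$ is proper. The manifold $M^n$ is an affine bundle over $\C$, hence diffeomorphic
to $\R^n$. The remaining statements follow from Theorem \ref{main1} and
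Lemma \ref{new}.\qed

\noindent\emph{Proof of Theorem \ref{main3}:} Choose a holomorphic map
$L^2\to\C P^1$ of degree larger than the genus of $L^2$, and let $W$ be the pullback of
the bundle given by Proposition \ref{curve} for $n=3$. It is an isotropic plane bundle.
The line bundle $\Lambda$ has a global unit section $e$, because it is pulled back from
the sphere. Thus $M^3=L^2\times\R$ and $F_\phi=h+te$.

The bundle $W^*$ is the sum of two line bundles whose degree exceeds twice the genus.
By the Riemann-Roch theorem, at any point $p$ it has holomorphic sections that vanish at
$p$ and have any prescribed derivative there. Adding such a section to $\phi$ does not
change $h(p)$. Hence (\ref{Z}) shows that, for each $(p,t)$, the real affine map
$\phi\mapsto Z(p,t)\in\bar W(p)$ is onto. Therefore
$$
\{(\phi,p,t)\in H^0(W^*)\times L^2\times\R:Z(p,t)=0\}
$$
is a submanifold of real codimension four. Its dimension is less than that of $H^0(W^*)$,
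so its projection to that space has measure zero. For any $\phi$ outside the projection,
$F=F_\phi$ is an immersion.

Since $|F|\geq|t|$, the map $F$ is proper. Since $L^2$ is compact and $Z$ is affine in $t$,
we have $dM\leq C(1+t^2)\,dA\,dt$ for a fixed area element $dA$ of $L^2$, and this gives
the volume bound. We conclude by Theorem \ref{main1} and Lemma \ref{new}.\qed

\section{The case of surfaces}

Let $g\colon L^2\to\R^4$ be a complete connected oriented minimal surface, and let
$\ell_1,\ell_2$ be the semi-axes of its ellipse of curvature. The Gaussian and normal
curvatures satisfy
$$
K=-\ell_1^2-\ell_2^2=-\frac12|\a|^2\quad\mbox{and}\quad|K^\perp|=2\ell_1\ell_2.
$$
If $\ell_1=\ell_2$ on an open subset, then $g$ is holomorphic. In fact, $\xi=g_z$ then
satisfies (\ref{xi}) everywhere. Unless $g$ is a plane, the span of $\xi$ and $\xi'$ is
generically a maximal null subspace of $\C^4$. It contains $\xi''$ and is therefore
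constant, so it defines the required complex structure.

\begin{proposition}\label{end} Assume that $g$ is stable on an end that is conformally
an annulus $\{r<|z|<1\}$, with $|z|\to 1$ at infinity. Then $g$ is holomorphic.
\end{proposition}

The proof uses a normal field whose length is essentially the reciprocal of the conformal
factor, as in the argument of Fischer-Colbrie-Schoen \cite{fs} for $\R^3$. The new point
is the choice of its direction.
\medskip

\proof We work on $\Omega=\{1-\epsilon<|z|<1\}$, where $\epsilon<\min\{1/2,1-r\}$ is
chosen below. Gradients, integrals and the $L^2$-norm $\|\cdot\|$ are those of the flat
metric, and $C$ denotes absolute constants. Write the induced metric as
$e^{2\omega}|dz|^2$ and set $b=-Ke^{2\omega}=\Delta\omega$.
\medskip

\noindent\emph{Step 1. The stability inequality.} Let $J$ be the rotation by $\pi/2$ in
the normal bundle. To a unit normal field $\nu$ on $\Omega$ we associate the vector field
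$E=(E^1,E^2)$ given by
$$
\<\nap\nu,J\nu\>=E^1dy-E^2dx.
$$
The function $c=-\dv E$ does not depend on $\nu$ and satisfies
$|c|=|K^\perp|e^{2\omega}$. Hence
\be\label{bc}
b-|c|=(\ell_1-\ell_2)^2e^{2\omega}\geq 0.
\ee
Fix one such field $E_0$. Rotating $\nu$ shows that a vector field $E$ is associated to a
unit normal field if and only if $\dv E=-c$ and the flux of $E-E_0$ across the circles
$|z|=\mathrm{const}$ lies in $2\pi\Z$. For any such $E$ and any Lipschitz function $\Phi$
with compact support, the inequality $Q(\Phi\nu)+Q(\Phi J\nu)\geq 0$ reads
\be\label{stab}
\int\big(|\nabla\Phi|^2+|E|^2\Phi^2-b\,\Phi^2\big)\geq 0.
\ee

\noindent\emph{Step 2. The normal field.} For $k>0$ let $f=|z|^ke^{-\omega}$, so that
$\Delta\log f=-b$. There is a smooth function $u$ on $\Omega$ with
\be\label{u}
\Delta u+2\nabla\log f\cdot\nabla u=2(bu-c)\quad\mbox{and}\quad|u|\leq 1.
\ee
To see this, solve the equation with zero boundary values on compact annuli exhausting
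$\Omega$. By (\ref{bc}) the constants $1$ and $-1$ are a supersolution and a subsolution,
so the solutions lie between them. By the interior Schauder estimates a subsequence
converges.

It follows from (\ref{u}) that $u\nabla\log f+\frac12\nabla u$ has divergence $-c$. Thus
we can choose $\lambda=\lambda_0\log|z|$, with a constant $|\lambda_0|\leq 1/2$, so that
$$
E=u\nabla\log f+\frac12\nabla u+\nabla\lambda
$$
is associated to a unit normal field. Notice that $|\lambda|\leq\epsilon$ and
$|\nabla\lambda|\leq 1$. Set $\rho=fe^{u\lambda}$ and $q=1-u^2$. Then
$$
\dv(\nabla\log\rho-\lambda\nabla u)=-b+\nabla u\cdot\nabla\lambda.
$$
Consequently, for any Lipschitz function $\psi$ with compact support,
\be\label{parts}
\int b\psi=\int\big((\nabla\log\rho-\lambda\nabla u)\cdot\nabla\psi
+\psi\,\nabla u\cdot\nabla\lambda\big),\qquad\int c\psi=\int E\cdot\nabla\psi.
\ee

\noindent\emph{Step 3. The estimate.} Let $\chi$ be Lipschitz with compact support in
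$\Omega$, and put $\Phi=\chi\rho$. We introduce the vector fields
$$
Y=\Phi\nabla\log\rho,\quad N=\rho\nabla\chi,\quad T=\Phi\nabla u,\quad
S=q\Phi\nabla\lambda,\quad G=S-u\lambda T,\quad U=qY.
$$
In these terms $\nabla\Phi=Y+N$ and $\Phi E=uY+\frac12T+G$. Decompose
$$
b=b_0+\frac12bq+cu,\quad\mbox{where}\quad b_0=\frac12b(1+u^2)-cu.
$$
From (\ref{bc}) and $|u|\leq 1$ we have
\be\label{b0}
b_0\geq\frac12(b-|c|)\quad\mbox{and}\quad b_0\geq\frac12b(1-|u|)^2\geq\frac18bq^2.
\ee
Taking $\psi=q\Phi^2/2$ and $\psi=u\Phi^2$ in the two equations (\ref{parts}) gives
\begin{eqnarray*}
\int\frac12bq\Phi^2&=&\int\Big((Y-\lambda T)\cdot(qY+qN-uT)+\frac12S\cdot T\Big),\\
\int cu\Phi^2&=&\int\Big(uY+\frac12T+G\Big)\cdot(T+2uY+2uN).
\end{eqnarray*}
When these are substituted into (\ref{stab}), the terms in $|Y|^2$, $Y\cdot G$ and
$T\cdot G$ cancel. Setting $D=\int(b_0\Phi^2+\frac14|T|^2)$, what remains is
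\begin{eqnarray}\label{key}
D&\leq&\int\Big(U\cdot(N+\lambda T)+|N|^2+|G|^2-u\lambda|T|^2\nonumber\\
&&\qquad+\,(\lambda q-u)\,T\cdot N-2u\,G\cdot N-\frac12S\cdot T\Big).
\end{eqnarray}

We have $\|T\|^2\leq 4D$, so it remains to bound $S$ and $U$. Since
$\nabla(q\Phi)=U+qN-2uT$ and $\Omega$ has width $\epsilon$, the Poincar\'e inequality gives
\be\label{S}
\|S\|\leq\|q\Phi\|\leq C\epsilon\,(\|U\|+\|N\|+\|T\|).
\ee
Taking $\psi=q^2\Phi^2$ in the first equation of (\ref{parts}) and using (\ref{b0}), we
obtain
$$
\int\Big(2(U-\lambda qT)\cdot(U+qN-2uT)+q\,S\cdot T\Big)=\int bq^2\Phi^2\leq 8D.
$$
Together with (\ref{S}), this yields $\|U\|\leq C(\sqrt D+\|N\|)$. Hence
$\|S\|+\|G\|\leq C\epsilon(\sqrt D+\|N\|)$, and (\ref{key}) becomes
$$
D\leq C\epsilon D+C\|N\|(\sqrt D+\|N\|).
$$
We fix $\epsilon$ so small that $C\epsilon\leq 1/2$ here, and conclude that
$D\leq C\|N\|^2$. Since $e^{-1}\leq\rho/f\leq e$, it follows from (\ref{bc}) and
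(\ref{b0}) that
\be\label{final}
\int(\ell_1-\ell_2)^2\chi^2|z|^{2k}\leq C\int|\nabla\chi|^2|z|^{2k}e^{-2\omega},
\ee
where $C$ is independent of $k$ and $\chi$.
\medskip

\noindent\emph{Step 4. Completeness.} Fix $r_1\in(1-\epsilon,1)$ and a smooth function
$0\leq\chi_0\leq 1$ that vanishes near $|z|=1-\epsilon$ and equals one for $|z|\geq r_1$.
Since $L^2$ is complete, there are Lipschitz functions $0\leq\chi_R\leq 1$ with compact
support in $L^2$ that equal one on the geodesic ball of radius $R$ about a fixed point and
satisfy $|\nabla\chi_R|\leq e^\omega/R$ on $\Omega$. Thus
$$
\int|\nabla\chi_R|^2|z|^{2k}e^{-2\omega}\leq\pi/R^2.
$$
Taking $\chi=\chi_0\chi_R$ in (\ref{final}) and letting $R\to\infty$ gives
$$
\int_{|z|>r_1}(\ell_1-\ell_2)^2\Big(\frac{|z|}{r_1}\Big)^{2k}
\leq C\int|\nabla\chi_0|^2e^{-2\omega}.
$$
The right-hand side is finite and independent of $k$. Letting $k\to\infty$, we obtain
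$\ell_1=\ell_2$ for $|z|>r_1$, and hence $g$ is holomorphic.\qed

\noindent\emph{Proof of Theorem \ref{main4}:} Suppose that $g$ is stable and that $L^2$ has
finite topology. Each end of $L^2$ is conformally either a punctured disk or an annulus as
in Proposition \ref{end}. If some end is of the second kind, then $g$ is holomorphic by that
result. Otherwise $L^2$ is a closed Riemann surface with finitely many points removed. It is
then parabolic, and the theorem of Micallef stated in the introduction applies. If instead
the lift of $g$ to the universal cover is stable, we apply what was just proved to the
lift.\qed

\end{document}
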